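\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cat}{\mathrm{cat}}

\title{\bf The energy identity for Sacks-Uhlenbeck $\alpha$-harmonic maps forces the target to be elliptic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemann surface and $N$ a closed Riemannian manifold. We prove that if the energy identity holds for all bounded sequences of null-homotopic $\alpha$-harmonic maps from $M$ to $N$, then
$$\sum_{k\ge2}\dim\pi_k(N)\otimes\Q\le\dim N .$$
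If moreover $M$ has positive genus and $\pi_1(N)$ is finite, then the loop space homology of the universal cover of $N$ grows polynomially over every field. When one of these conclusions is violated, for instance on a K3 surface, the identity fails for every metric, within one homotopy class, at almost every large energy. It then also fails for every coercive Palais-Smale regularization of the Dirichlet energy. Finally, we give a homotopic sequence which satisfies the energy identity and has necks of infinite length. This answers a question of Li and Wang.
\end{abstract}

\section{Introduction}

Throughout, $(M,g)$ is a closed Riemann surface and $(N,h)\subset\R^K$ is a closed connected Riemannian manifold of dimension $n$, with universal cover $\tilde N$. Harmonic maps are the critical points of
$$E(u)=\int_M|\nabla u|^2dV_g .$$
Since $E$ violates the Palais-Smale condition, Sacks and Uhlenbeck \cite{SU} replaced it by
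$$E_\alpha(u)=\int_M(1+|\nabla u|^2)^\alpha dV_g,\qquad\alpha>1,$$
whose critical points are the $\alpha$-harmonic maps.

Let $\alpha_k\to1$ and let $u_k$ be $\alpha_k$-harmonic, with $E_{\alpha_k}(u_k)$ bounded. A subsequence converges to a harmonic map $u_0$ off a finite set. At that set, harmonic spheres $v^1,\dots,v^{n_0}$ bubble off at scales $\lambda_k^j$. Critical values of $E_\alpha$ give information on the energies of harmonic maps when the {\it energy identity} holds:
\begin{equation}\label{EI}
\lim_{k\to\infty}E(u_k)=E(u_0)+\sum_jE(v^j).
\end{equation}
Li and Wang \cite[Theorem 1.1 and Remark 2]{LW1} proved the weak identity
\begin{equation}\label{weak}
\lim_{k\to\infty}E_{\alpha_k}(u_k)=|M|+E(u_0)+\sum_j\mu_j^2E(v^j),
\qquad\mu_j=\lim_{k\to\infty}(\lambda^j_k)^{2-2\alpha_k}\ge1,
\end{equation}
and showed that (\ref{EI}) holds exactly when all $\mu_j=1$. They also showed that the necks converge to geodesics. By \cite[Proposition 1.4]{LW1}, along subsequences, (\ref{EI}) is equivalent to $\|\nabla u_k\|_{C^0}^{\alpha_k-1}\to1$. Likewise, the necks have finite length exactly when $\|\nabla u_k\|_{C^0}^{\sqrt{\alpha_k-1}}$ stays bounded.

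The identity (\ref{EI}) is known in the following cases:
\begin{itemize}
\item minimizers in a fixed homotopy class \cite{CT};
\item suitably selected minimax sequences \cite{J,L2};
\item sequences of bounded Morse index, if $N$ has positive Ricci curvature \cite{LLW} or finite fundamental group \cite{GZ1};
\item all sequences, if $N$ is a round sphere \cite{LZ} or a homogeneous space \cite{BR}.
\end{itemize}
On the other side, Li and Wang \cite{LW2} found a counterexample for a particular metric on $T^3\#T^3$, and Gao and Zhu \cite{GZ2} gave free boundary versions of it. These examples consist of minimizers in pairwise distinct homotopy classes, and they rely on an infinite fundamental group.

This leaves the question of which targets satisfy the energy identity. We show that there is a strong topological obstruction, which no choice of metric removes.

\begin{thm}\label{main}
Let $M$ and $N$ carry arbitrary smooth metrics, and assume one of the following.

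{\rm(a)} $\sum_{k\ge2}\dim\pi_k(N)\otimes\Q>n$.

{\rm(b)} $M$ has positive genus, $\pi_1(N)$ is finite, and for some prime $p$ the sums $\sum_{i\le q}\dim H_i(\Omega\tilde N;\F_p)$ are not bounded by a polynomial in $q$.

Then there is a constant $A$ such that for every $c>A$ there are $\alpha_k\to1$ and null-homotopic $\alpha_k$-harmonic maps $u_k:M\to N$ with
$$E_{\alpha_k}(u_k)=|M|+c .$$
For all $c$ outside a set of measure zero, no subsequence of $u_k$ satisfies (\ref{EI}).

If $M$ has positive genus and $N$ is simply connected, the same is true in every homotopy class, with $A$ depending on the class.
\end{thm}

A simply connected space of finite cohomological dimension is {\it rationally elliptic} if its homotopy groups have finite total rank. It is {\it elliptic over a field} if its loop space homology over that field grows polynomially. Bott's conjecture predicts ellipticity under nonnegative sectional curvature. Theorem \ref{main} derives it from the energy identity.

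\begin{cor}\label{cor}
Suppose that, for one surface $M$ and one metric on $N$, (\ref{EI}) holds for all bounded sequences of null-homotopic $\alpha$-harmonic maps. Then $\tilde N$ is rationally elliptic. In particular $\dim H_*(\tilde N;\Q)\le2^n$ and $\chi(\tilde N)\ge0$. If $M$ has positive genus and $\pi_1(N)$ is finite, then $\tilde N$ is elliptic over every field.
\end{cor}

The two numerical statements are standard properties of rationally elliptic spaces \cite[\S32]{FHT2}.

\begin{rem}
The energy identity thus fails for every metric on the following manifolds.
\begin{itemize}
\item Every simply connected $4$-manifold with $b_2\ge3$. Five homotopy types remain, and three of them, $S^4$, $\mathbb{CP}^2$ and $S^2\times S^2$, satisfy the identity with their homogeneous metrics \cite{BR}.
\item Every nontrivial connected sum of orientable $3$-manifolds other than $\mathbb{RP}^3\#\mathbb{RP}^3$, since $\pi_2$ then has infinite rank.
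\item For $M$ of positive genus, every simply connected $5$-manifold except the four elliptic ones \cite{PP}. These are $S^5$, $SU(3)/SO(3)$ and the two $S^3$-bundles over $S^2$.
\end{itemize}
\end{rem}

One may hope that a better approximation of $E$ would behave differently. Our second result rules this out. Let $W=W^{l,q}(M,N)$, with $l\ge1$ an integer, $1<q<\infty$ and $lq>2$. By a {\it regularization} of $E$ we mean a family of $C^1$ functions $\mathcal E_\epsilon:W\to[0,\infty)$, $0<\epsilon\le1$, which satisfy the Palais-Smale condition and the following three conditions.

{\bf R1}. For each $c$ and each compact $J\subset(0,1]$, the set $\bigcup_{\epsilon\in J}\{\mathcal E_\epsilon\le c\}$ is bounded in $W$.

{\bf R2}. $\mathcal E_\epsilon(u)$ is continuous in $\epsilon$, uniformly for $u$ in bounded subsets of $W$.

{\bf R3}. $\mathcal E_\epsilon\to E$ as $\epsilon\to0$, uniformly on compact subsets of $C^\infty(M,N)$.

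An example is the functional $E(u)+\epsilon\int|\Delta u|^2$ of Lamm \cite{L1}.

\begin{thm}\label{reg}
Assume {\rm(a)} or {\rm(b)}, and let $A$ be as in Theorem \ref{main}. For every regularization, every $c>A$ is a critical value of $\mathcal E_{\epsilon_k}$ for some sequence $\epsilon_k\to0$. Almost every such $c$ is not the sum of the energies of a harmonic map $M\to N$ and finitely many harmonic spheres.
\end{thm}

Problem 1 of \cite{LW1} asks whether the necks must have finite length when the $u_k$ are homotopic and satisfy the energy identity. The answer is no.

\begin{thm}\label{neck}
Let $M=\R^2/\Z^2$ and let $N\subset\mathbb{CP}^3$ be a smooth cubic surface with any K\"ahler metric. There is a homotopy class $\beta$, with $m=\inf_\beta E$, such that:

1) the conclusion of Theorem \ref{main} holds in $\beta$ with $A=m$;

2) $\beta$ contains a bounded sequence of $\alpha_k$-harmonic maps, $\alpha_k\to1$, which satisfies (\ref{EI}) and has $\|\nabla u_k\|_{C^0}^{\sqrt{\alpha_k-1}}\to\infty$. Thus its necks do not have finite length.
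\end{thm}

We describe the method. A neck of any length can be attached to a bubble at an arbitrarily small cost in Dirichlet energy; this was used in \cite{DK,LW1}. Letting the neck vary in a family, we realize commutators of arbitrarily high degree in the loop space with bounded energy. One such family may be deformable into a fixed equicontinuous set of maps, because the base point is free to slide along the neck. The key step, Proposition \ref{key}, shows that this is impossible for $n+1$ such families placed side by side. Their minimax values for $E_\alpha$ are therefore large for fixed $\alpha$, but bounded as $\alpha\to1$. We conclude by the intermediate value theorem in $\alpha$, a device taken from \cite{LW2}.

The proof of Proposition \ref{key} rests on the cup-length argument of Lusternik and Schnirelmann. The use of more factors than the category of $N$ was suggested by Gerko's bound on the number of Tor-independent modules \cite{G}. The algebraic input is the theory of depth of F\'elix, Halperin, Thomas and their coauthors.

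\section{Preliminary}

A {\it family} is a continuous map $U:Z\to C^0(M,N)$, where $Z$ is a connected finite complex and the maps $U_z$ are uniformly Lipschitz. Its energy is $\sup_zE(U_z)$. We use the same words for other domains. Homotopies are taken in $C^0$. Piecewise linear interpolation, followed by the nearest point projection $\Pi$ onto $N$, deforms any continuous map of $Z$ into a family.

\subsection{Minimax values}

For a family $U$ and $\alpha>1$, put
$$m_U(\alpha)=\inf_V\max_{z\in Z}E_\alpha(V_z),$$
where $V$ ranges over the continuous maps $Z\to W^{1,2\alpha}(M,N)$ homotopic to $U$. The functional $E_\alpha$ satisfies the Palais-Smale condition, and its critical points are smooth for $\alpha$ near $1$ \cite{SU}. By the minimax principle \cite{P}, $m_U(\alpha)$ is the $\alpha$-energy of an $\alpha$-harmonic map homotopic to the maps $U_z$.

\begin{lem}\label{cont}
The function $m_U$ is continuous on $(1,\infty)$, and
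$$\limsup_{\alpha\to1}m_U(\alpha)\le|M|+\sup_zE(U_z).$$
\end{lem}

\begin{proof}
Let $S_tu=\Pi(e^{t\Delta}u)$. If the Gauss curvature of $M$ is at least $-\kappa$, then
$$|\nabla e^{t\Delta}u|^2\le e^{2\kappa t}e^{t\Delta}|\nabla u|^2 .$$
On an equicontinuous set of maps, $e^{t\Delta}u\to u$ uniformly as $t\to0$. So for small $t$ the map $S_t$ is defined there, is homotopic to the identity, and satisfies
$$1+|\nabla S_tu|^2\le(1+o(1))\,e^{t\Delta}(1+|\nabla u|^2).$$
By Jensen's inequality, $E_\alpha(S_tu)\le(1+o(1))E_\alpha(u)$ for $\alpha\ge1$ in a bounded range. For fixed $t$, the map $S_t$ is continuous from $C^0$ to $C^\infty$, and $|\nabla S_tu|\le C(t)$. Testing with $S_tU$ gives the second assertion. It also shows that $m_U$ is bounded on each compact interval $J\subset(1,\infty)$.

Let $\eta>0$ and $\alpha,\alpha'\in J$, and let $V$ be within $\eta$ of optimal for $\alpha$. By Morrey's inequality, the maps $V_z$ lie in an equicontinuous set which does not depend on $\alpha$. Hence there is $t=t(\eta)$, independent of $\alpha$, with $E_\alpha(S_tV_z)\le m_U(\alpha)+2\eta$. The gradient bound then gives
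$$m_U(\alpha')\le m_U(\alpha)+2\eta+C(\eta)|\alpha-\alpha'| .$$
Since $\alpha$ and $\alpha'$ can be interchanged, $m_U$ is continuous.
\end{proof}

\subsection{The energies of bubble trees}

Let $\mathcal S$ be the set of all sums $E(u_0)+\sum_{j=1}^{n_0}E(v^j)$, where $u_0:M\to N$ and $v^j:S^2\to N$ are harmonic and $n_0\ge0$.

\begin{lem}\label{sard}
$\mathcal S$ has Lebesgue measure zero.
\end{lem}

\begin{proof}
The Jacobi operator of a harmonic map $u$ is elliptic and self-adjoint. The Lyapunov-Schmidt reduction \cite[\S3.13]{S} therefore gives a $C^\infty$ function $\phi$ on an open subset of its finite-dimensional kernel, such that the energy of every harmonic map $C^3$-close to $u$ is a critical value of $\phi$. By separability, countably many such functions account for all harmonic maps from $M$ and from $S^2$. Every element of $\mathcal S$ is then a critical value of one of countably many smooth functions
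$$(\xi_0,\dots,\xi_{n_0})\mapsto\phi_0(\xi_0)+\dots+\phi_{n_0}(\xi_{n_0}).$$
The lemma follows from Sard's theorem.
\end{proof}

\section{The proof of Theorem \ref{main}}

Let $d=2$ if $M$ is a sphere, and $d=1$ otherwise. Fix $x_0\in S^d$ and $y_0\in N$. Let $\mathcal L$ be the space of null-homotopic continuous maps $S^d\to N$, and let
$$F=\{u\in\mathcal L:u(x_0)=y_0\}.$$
Thus $F$ is the identity component of $\Omega^dN$. It is a connected H-space.

Homology is taken with coefficients in a field $\F$. We call a map into $F$
\begin{itemize}
\item {\it $m$-trivial} if it induces zero on $H_j$ for $0<j\le m$;
\item {\it trivial} if it is $m$-trivial for all $m$;
\item {\it $m$-essential} if it is $m$-trivial but not trivial.
\end{itemize}

\subsection{An obstruction to equicontinuity}

\begin{pro}\label{key}
For each equicontinuous set $\mathcal K\subset\mathcal L$ there is an integer $D$ with the following property. Let $Z$ be a finite complex and let $f:Z\to F$ be $D$-trivial. If $f$ is homotopic in $\mathcal L$ to a map into $\mathcal K$, then
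$$f^*(e_1\smile\dots\smile e_{n+1})=0$$
for all classes $e_i\in H^*(F)$ of positive degree.
\end{pro}

\begin{proof}
Let $\mathcal G=\mathrm{Diff}(N)$ and let $\mathcal G_0$ be the stabilizer of $y_0$. The group $\mathcal G_0$ acts on $F$ by composition, and it fixes the constant map. We first observe:
\begin{equation}\label{obs}
\text{if $v:T\to F$ is $m$-trivial, so is $\gamma\cdot v$, for every map $\gamma:T\to\mathcal G_0$.}
\end{equation}
Indeed, by the K\"unneth formula, the maps $(\gamma,v)$ and $(\gamma,\mathrm{const})$ from $T$ to $\mathcal G_0\times F$ agree on $H_j$ for $j\le m$. The action sends the second one to a constant map.

Cover $N$ by $n+1$ open sets, each contractible in $N$. Evaluation at $y_0$ is a fibre bundle $\mathcal G\to N$, so it has a section $\sigma_i$ over the $i$-th set. Shrink the cover to open sets $O_1,\dots,O_{n+1}$ whose closures lie in the original ones. Then
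$$\mathcal K'=\{\sigma_i(u(x_0))^{-1}\circ u:\ u\in\mathcal K,\ u(x_0)\in O_i,\ 1\le i\le n+1\}$$
is an equicontinuous subset of $F$.

Take a fine triangulation of $S^d$ with $x_0$ as a vertex and with $b$ other vertices. Linear interpolation followed by $\Pi$ deforms the inclusion $\mathcal K'\to F$ to a map which factors through an open subset of $N^b$. Put $D=nb$. Then
\begin{equation}\label{dim}
H_j(\mathcal K')\to H_j(F)\ \text{ is zero for }j>D .
\end{equation}

Now let $f_t$ be a homotopy in $\mathcal L$ with $f_0=f$ and $f_1(Z)\subset\mathcal K$. Lift the homotopy $y_t(z)=f_t(z)(x_0)$ to $\varphi_t:Z\to\mathcal G$, with $\varphi_0=\mathrm{id}$. Then $\varphi_t^{-1}\circ f_t$ is a homotopy in $F$ from $f$ to $f'=\varphi_1^{-1}\circ f_1$.

On the open set $Z_i=y_1^{-1}(O_i)$ define
$$w_i=\sigma_i(y_1)^{-1}\circ f_1:Z_i\to\mathcal K',\qquad
\gamma_i=\varphi_1^{-1}\circ\sigma_i(y_1):Z_i\to\mathcal G_0 .$$
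Then $f'=\gamma_i\cdot w_i$ on $Z_i$. The restriction $f'|_{Z_i}$ is $D$-trivial, so $w_i=\gamma_i^{-1}\cdot f'$ is $D$-trivial by (\ref{obs}). By (\ref{dim}), $w_i$ is trivial as a map into $F$. Applying (\ref{obs}) again, we find that $f'|_{Z_i}$ is trivial.

Hence $f^*e_i$ vanishes on $Z_i$, and so it comes from $H^*(Z,Z_i)$. The product of these classes comes from $H^*(Z,\bigcup_iZ_i)=0$.
\end{proof}

\subsection{Putting $n+1$ families side by side}

Let $\Sigma$ be the closed unit disc if $d=2$, and the annulus $(\R/\Z)\times[-1,1]$ if $d=1$. A {\it piece} is a family of maps $\Sigma\to N$ which equal $y_0$ on $\partial\Sigma$ and are null-homotopic relative to $\partial\Sigma$.

The {\it trace} of a piece is a map from its parameter space to $F$. For $d=2$ it is the family itself, regarded on $\Sigma/\partial\Sigma=S^2$. For $d=1$ it is the restriction of the family to the segment $\{0\}\times[-1,1]$.

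\begin{pro}\label{side}
Suppose there are a field $\F$ and a constant $A_1$ such that, for every $m$, some piece of energy at most $A_1$ has an $m$-essential trace. Then there is a constant $A$ with the following property. For each equicontinuous set $\mathcal K\subset C^0(M,N)$, there is a family $U$ of null-homotopic maps $M\to N$, of energy at most $A$, which is not homotopic to a map into $\mathcal K$.
\end{pro}

\begin{proof}
Put $r=n+1$, and embed $r$ disjoint copies of $\Sigma$ smoothly in $M$.

If $d=2$, take $x_0$ outside these copies and let $\ell$ be the identity of $M=S^2$. If $d=1$, take the copies parallel to a nonseparating simple closed curve. In that case let $\ell:S^1\to M$ be a loop, based outside the copies, which crosses each of them exactly once, along $\{0\}\times[-1,1]$.

Let $D$ be given by Proposition \ref{key} for the set $\{u\circ\ell:u\in\mathcal K\}\cap\mathcal L$. Choose successively $r$ pieces of energy at most $A_1$, with traces $\tau_i:Y_i\to F$, such that $\tau_i$ is $m_i$-essential for
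$$m_i=D+\dim Y_1+\dots+\dim Y_{i-1}.$$
Put the $i$-th piece on the $i$-th copy of $\Sigma$, and extend by $y_0$. This gives a family $U$ on $Z=Y_1\times\dots\times Y_r$. Its energy is at most $A=CrA_1$, where $C$ depends only on the embeddings.

The map $f(z)=U_z\circ\ell$ is homotopic to the product $\tau_1\cdots\tau_r$ in the H-space $F$. In particular it is $D$-trivial.

Let $p_i>m_i$ be the lowest positive degree in which $\tau_{i*}\ne0$. Choose $\xi_i\in H_{p_i}(Y_i)$ and $e_i\in H^{p_i}(F)$ with $\langle e_i,w_i\rangle=1$, where $w_i=\tau_{i*}\xi_i$. By the choice of $p_i$, the class $w_i$ is primitive. Also $p_i\le\dim Y_i$, so that $p_{i+1}>p_1+\dots+p_i$.

The iterated coproduct of $w_1\cdots w_r$ is a signed sum over all ways of distributing the $w_i$ among $r$ tensor factors. Distinct subsets of $\{p_1,\dots,p_r\}$ have distinct sums. So the only term of multidegree $(p_1,\dots,p_r)$ is $\pm w_1\otimes\dots\otimes w_r$. Therefore
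$$\langle f^*(e_1\smile\dots\smile e_r),\,\xi_1\times\dots\times\xi_r\rangle
=\langle e_1\smile\dots\smile e_r,\,w_1\cdots w_r\rangle=\pm1 .$$
By Proposition \ref{key}, $U$ is not homotopic to a map into $\mathcal K$.
\end{proof}

\subsection{Commutators with bounded energy}

Let $\gamma:[0,1]\to N$ be a Lipschitz loop at $y_0$. Let $\psi:\Sigma\to[0,1]$ be a Lipschitz function which vanishes on $\partial\Sigma$. Suppose that $u:\Sigma\to N$ equals $y_0$ outside $\{\psi=1\}$. We {\it attach the neck $\gamma$} to $u$ by setting
$$\gamma*u=u\ \text{ on }\{\psi=1\},\qquad\gamma*u=\gamma\circ\psi\ \text{ elsewhere}.$$
Then
\begin{equation}\label{cost}
E(\gamma*u)\le E(u)+\mathrm{Lip}(\gamma)^2\int|\nabla\psi|^2 .
\end{equation}
We use the radial function $\psi_\epsilon$ which equals $1$ for $|\xi|\le\epsilon$, equals $0$ for $|\xi|\ge\sqrt\epsilon$, and is affine in $\log|\xi|$ in between. It satisfies $\int|\nabla\psi_\epsilon|^2=4\pi/|\log\epsilon|$.

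Suppose $u$ is supported in the disc $\{|\xi|\le\epsilon\}$ and $\psi=\psi_\epsilon$. Slicing the plane by parallel lines identifies $\Omega^2N$ with $\Omega(\Omega N)$. The central slices of $\gamma*u$ are the slices of $u$ conjugated by $\gamma$, and the remaining ones contract $\gamma\gamma^{-1}$. Thus $\gamma*u$ is homotopic, naturally in $\gamma$ and $u$, to the pointwise conjugate $\gamma u\gamma^{-1}$.

Recall that for $x\in\pi_j(N)$ and $a\in\pi_k(N)$, regarded as maps into $\Omega N$, the commutator
$$xax^{-1}a^{-1}:S^{j-1}\times S^{k-1}\to\Omega N$$
factors up to homotopy through $S^{j+k-2}$. There it represents, up to sign, the Whitehead product $[x,a]\in\pi_{j+k-1}(N)$.

\begin{lem}\label{disc}
Let $d=2$ and $a\in\pi_k(N)$, $k\ge3$. There is a constant $A_1$ such that for every $j\ge2$ and $x\in\pi_j(N)$ there is a piece of energy at most $A_1$ whose trace is homotopic to
$$S^{j-1}\times S^{k-2}\longrightarrow S^{j+k-3}\stackrel{\pm[x,a]}{\longrightarrow}F .$$
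Here the first map is the collapse.
\end{lem}

\begin{proof}
Represent $a$ by a piece $a_t$, $t\in S^{k-2}$, of energy $A_0$. Represent $x$ by a family of loops $x_z$, $z\in S^{j-1}$. Take two disjoint round discs in $\Sigma$. On the first, put $a_t$, rescaled to radius $\epsilon$, and attach the neck $x_z$. On the second, put the mirror image of $a_t$.

By conformal invariance and (\ref{cost}), the energy is at most $2A_0+1$ once $\epsilon$ is small, depending on $x$. As a family in $\Omega(\Omega N)$, the result is homotopic to the pointwise commutator $x_za_tx_z^{-1}a_t^{-1}$.
\end{proof}

On the annulus we can treat any compact family of loops, and not only a spherical one.

\begin{lem}\label{ann}
Let $d=1$. Let $G$ be a connected finite complex and $a:G\to F$ a map. There is a constant $A_1$ such that, for every connected finite complex $Y$ and every $x:Y\to F$, there is a piece of energy at most $A_1$ whose trace is homotopic to the commutator $xax^{-1}a^{-1}:Y\times G\to F$.
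\end{lem}

\begin{proof}
It suffices to realize $xax^{-1}$ with energy bounded independently of $x$. Indeed, taking $x$ constant and replacing $a$ by $a^{-1}$ then realizes $a^{-1}$, and the two annuli can be stacked. We may assume that $a$ and $x$ are families of Lipschitz loops.

Since $F$ is connected, $G$ is covered by open sets $G_1,\dots,G_b$ on which there are homotopies $h_i(\zeta,s)\in F$ with
$$h_i(\zeta,0)=a(\zeta),\qquad h_i(\zeta,1)\equiv y_0 .$$
We may take the maps $(s,t)\mapsto h_i(\zeta,s)(t)$ to be uniformly Lipschitz.

Choose a partition of unity $\lambda_i$ on $G$, and functions $\rho_i:G\to[0,1]$ supported in $G_i$, such that $\rho_i=1$ on the support of $\lambda_i$. On the unit square define
$$B_i^\zeta(s,t)=h_i(\zeta,s\rho_i(\zeta))(t),$$
which is understood as $a(\zeta)(t)$ if $\zeta\notin G_i$. This map equals $y_0$ on the top and bottom edges, and it equals $a(\zeta)$ on the left edge. It equals $y_0$ on the right edge whenever $\lambda_i(\zeta)>0$.

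Let $\epsilon$ be small. Starting at $s=0$, fill the band $(\R/\Z)\times[0,\epsilon]$ by laying down, for $i=1,\dots,b$ in turn,
\begin{itemize}
\item a square of side $\epsilon$ carrying $B_i^\zeta$;
\item a gap of length $(1-2b\epsilon)\lambda_i(\zeta)$ carrying the constant $y_0$;
\item a square of side $\epsilon$ carrying the mirror image of $B_i^\zeta$.
\end{itemize}
The lengths add up to $1$, and the values match along all edges. Extending by $y_0$, we get a family $u^\zeta$ on $\Sigma$. By conformal invariance its energy is at most a constant $A_0$ independent of $\epsilon$. Its trace is $a$, up to reparametrization. As a loop in $F$, $u^\zeta$ is a product of paths each followed by its reverse, so it is null-homotopic.

Let $\psi^\zeta$ be the maximum of the translates of $\psi_\epsilon$ to the centres of the $2b$ squares. It depends continuously on $\zeta$, it equals $1$ on the squares, and
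$$\int|\nabla\psi^\zeta|^2\le8\pi b/|\log\epsilon| .$$
For $(\eta,\zeta)\in Y\times G$, attach the neck $x(\eta)$ to $u^\zeta$ by means of $\psi^\zeta$. The resulting maps are null-homotopic relative to $\partial\Sigma$, because $x(\eta)$ is a contractible loop. By (\ref{cost}), their energy is at most $A_0+1$ if $\epsilon$ is small, depending on $x$.

Along $\{0\}\times[-1,1]$, the function $\psi^\zeta$ goes from $0$ to $1$, equals $1$ on $[0,\epsilon]$, and returns to $0$. Deforming it linearly to a monotone function on each of the two outer intervals shows that the trace is homotopic to $xax^{-1}$.
\end{proof}

\subsection{The case (a)}

We use three results on a simply connected CW complex $X$ with finite skeleta. Let $L_X=\pi_*(\Omega X)\otimes\Q$ be its graded Lie algebra, and let $\cat_0$ denote rational category.
\begin{itemize}
\item If $X\to X'$ is a map to a simply connected space which is injective on $\pi_*\otimes\Q$, then $\cat_0X\le\cat_0X'$. This is the mapping theorem \cite[\S28]{FHT2}.
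\item If $\cat_0X<\infty$ and $\dim L_X<\infty$, then $\dim L_X\le2\,\cat_0X$ \cite[\S32]{FHT2}.
\item If $\cat_0X<\infty$, then the radical of $L_X$, that is, the sum of its solvable ideals, is finite-dimensional \cite{FHJLT}.
\end{itemize}

\begin{lem}\label{rad}
If a homogeneous element $a\in L_X$ is not in the radical, then $[x,a]\ne0$ for elements $x$ of arbitrarily high degree.
\end{lem}

\begin{proof}
Otherwise $a$ lies in the centralizer $C$ of the ideal $I=(L_X)_{>m}$, for some $m$. This centralizer is an ideal. Moreover, $C\cap I$ is abelian, and $C/(C\cap I)$ is nilpotent because its degrees are bounded. So $C$ is solvable, and $a$ is in the radical.
\end{proof}

\begin{lem}\label{rat}
Under {\rm(a)}, the hypothesis of Proposition \ref{side} holds with $\F=\Q$.
\end{lem}

\begin{proof}
Represent $n+1$ rationally independent higher homotopy classes by a map from a finite wedge of spheres to $\tilde N$. For $k=2,3,\dots$, attach finitely many $(k+1)$-cells to kill the kernel on $\pi_k$. This is possible because the homotopy groups of a simply connected finite complex are finitely generated.

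We obtain a simply connected complex $X$ with finite skeleta and a map $X\to\tilde N$ which is injective on homotopy groups. It satisfies
$$\dim L_X>n,\qquad\cat_0X\le\cat_0\tilde N\le n/2 .$$
Hence $L_X$ is infinite-dimensional, while its radical is finite-dimensional.

By Lemma \ref{rad}, there is $a\in\pi_k(N)$ with $k\ge3$ such that $[x,a]$ has infinite order for some $x\in\pi_j(N)$ with $j$ arbitrarily large. Apply Lemma \ref{disc} if $d=2$, and Lemma \ref{ann} with $G=S^{k-1}$ if $d=1$. The pieces have energy bounded independently of $x$.

Each trace is homotopic to the collapse of a product of two spheres onto $S^q$, where $q=j+k-1-d$, followed by a class of infinite order in $\pi_q(F)$. The rational Hurewicz map of a connected H-space is injective \cite{MM}. So the trace is $(q-1)$-essential.
\end{proof}

A stronger form of Lemma \ref{rad}, for finite complexes, can be found in \cite{FHT3}.

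\subsection{The case (b)}

Now $d=1$ and $\F=\F_p$. The algebra $H=H_*(F)=H_*(\Omega\tilde N)$ is a connected cocommutative Hopf algebra of finite type. We use the following results; see also the summary in \cite[\S4]{JM}.
\begin{itemize}
\item $H$ has finite depth, that is, $\Ext_H(\F,H)\ne0$ \cite{FHLT}.
\item A finitely generated, nilpotent, connected cocommutative Hopf algebra $K$ over $\F_p$ is a free module of finite rank over a central polynomial subalgebra with finitely many generators. It is also Gorenstein, that is, $\dim\Ext_K(\F,K)=1$ \cite[Theorems B and C]{FHT1}.
\end{itemize}
The next lemma belongs to the same circle of ideas. We include a proof for completeness.

\begin{lem}\label{hopf}
If $H$ is the union of an increasing sequence of finitely generated nilpotent Hopf subalgebras $K_j$, then $H$ has polynomial growth.
\end{lem}

\begin{proof}
Let $K_j$ be free of finite rank over the central subalgebra $\F[z_1,\dots,z_{d_j}]$. Its Hilbert series $P_j$ is a rational function with a pole of order $d_j$ at $1$. In particular $d_j$ is nondecreasing. Let $t_j$ be the degree of the rational function $P_j$. Thus $t_j$ is the top degree of $K_j/(z)$ minus $\sum_i|z_i|$.

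The $z_i$ form a central regular sequence. So $\Ext^{d_j}_{K_j}(\F,K_j)$ is the socle of $K_j/(z)$, with degrees lowered by $\sum_i|z_i|$. Since $K_j$ is Gorenstein, $\Ext_{K_j}(\F,K_j)$ is concentrated in homological degree $d_j$ and internal degree $t_j$.

The algebra $K_j$ is noetherian, and $H$ is a free $K_j$-module on generators of nonnegative degree \cite{MM}. Therefore
\begin{equation}\label{ext}
\Ext^{i,t}_{K_j}(\F,H)=0\quad\text{unless }i=d_j\text{ and }t\ge t_j .
\end{equation}
The bar construction of $H$ is the union of those of the $K_j$. By the $\lim^1$ exact sequence and (\ref{ext}), either $d_j\to\infty$ or $t_j\to\infty$ would force $\Ext_H(\F,H)=0$. So neither happens.

In particular $d_j$ is constant for $j\ge j_0$. For such $j$, the quotient $P_j/P_{j_0}$ counts a basis of $K_j$ over $K_{j_0}$, and it is finite at $1$. Hence it is a polynomial. Its degree $t_j-t_{j_0}$ is nondecreasing in $j$, and therefore bounded. It follows that $H$ is a finitely generated $K_{j_0}$-module, so $H$ has polynomial growth.
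\end{proof}

\begin{lem}\label{modp}
Under {\rm(b)}, the hypothesis of Proposition \ref{side} holds with $\F=\F_p$.
\end{lem}

\begin{proof}
The space $F$ has the homotopy type of a CW complex with finite skeleta. The image in $H$ of the homology of a skeleton is a finite-dimensional subcoalgebra, and it generates a Hopf subalgebra. By Lemma \ref{hopf}, there is a connected skeleton $a:G\to F$ for which this Hopf subalgebra $K$ is not nilpotent.

Define maps $\kappa_m:G^m\to F$ by
$$\kappa_1=a,\qquad\kappa_{m+1}=\kappa_m\,a\,\kappa_m^{-1}a^{-1}.$$
By Lemma \ref{ann}, for $m\ge2$ these are homotopic to traces of pieces whose energy is bounded independently of $m$.

On homology, the commutator map $F\times F\to F$ kills $w\otimes1$ and $1\otimes w$ for $w$ of positive degree. By induction, $\kappa_m$ is $(m-1)$-trivial. It remains to see that no $\kappa_m$ is trivial.

Let $C_m\subset K$ be the image of $\kappa_{m*}$. It is a subcoalgebra, and $C_1$ generates $K$. Suppose that $C_{m+1}=\F$. Then the identity $\kappa_ma\simeq\kappa_{m+1}\,a\,\kappa_m$ shows that $C_m$ commutes with $C_1$ in the graded sense. So $C_m$ generates a central Hopf subalgebra of $K$. In the quotient of $K$ by this subalgebra, the image of $C_m$ is $\F$. Repeating the argument, we find that $K$ is an iterated central extension of $\F$. Thus $K$ is nilpotent, which is a contradiction.
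\end{proof}

\subsection{The end of the proof}

By Lemmas \ref{rat} and \ref{modp}, Proposition \ref{side} applies. Let $A$ be its constant. Fix $c>A$, and fix $\alpha_0>1$ close to $1$. By Morrey's inequality, the set
$$\mathcal K=\{u\in W^{1,2\alpha_0}(M,N):E_{\alpha_0}(u)\le|M|+c+1\}$$
is equicontinuous. Let $U$ be the family which Proposition \ref{side} provides for $\mathcal K$. By the choice of $U$ and by Lemma \ref{cont},
$$m_U(\alpha_0)\ge|M|+c+1,\qquad\limsup_{\alpha\to1}m_U(\alpha)\le|M|+A .$$
Since $m_U$ is continuous, $m_U(\alpha)=|M|+c$ for some $\alpha\in(1,\alpha_0)$. This value is attained by a null-homotopic $\alpha$-harmonic map. Letting $\alpha_0\to1$ gives the sequence $u_k$.

If a subsequence satisfies (\ref{EI}), then all $\mu_j=1$ in (\ref{weak}), and so $c\in\mathcal S$. By Lemma \ref{sard}, this excludes only a set of values $c$ of measure zero.

Finally, let $M$ have positive genus and let $N$ be simply connected. Every homotopy class then contains a Lipschitz map which equals $y_0$ outside a small disc. Choose this disc disjoint from $\ell$ and from the annuli of Proposition \ref{side}, and insert that map into every $U_z$. The maps $U_z\circ\ell$ do not change, and the energy increases by a constant. The same argument now applies in the given class. This proves Theorem \ref{main} and Corollary \ref{cor}. \hfill$\Box$

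\section{Other regularizations, and necks near the minimum}

\subsection{The proof of Theorem \ref{reg}}

For a family $U$, define $m_U(\epsilon)$ as in Section 2, with $\mathcal E_\epsilon$ and $W$ in place of $E_\alpha$ and $W^{1,2\alpha}$. It is a critical value by the minimax principle. Testing with $S_tU$ and using {\bf R3}, we get
$$\limsup_{\epsilon\to0}m_U(\epsilon)\le\sup_zE(U_z).$$
The same test family and {\bf R2} show that $m_U$ is bounded on each compact $J\subset(0,1]$. By {\bf R1}, the nearly optimal families for $\epsilon\in J$ lie in one bounded subset of $W$. Hence $m_U$ is continuous, by {\bf R2}.

Fix $c>A$ and $\epsilon_0\in(0,1]$. Since $lq>2$, the set $\{\mathcal E_{\epsilon_0}\le c+1\}$ is equicontinuous. Proposition \ref{side} gives a family $U$ of energy at most $A$ with $m_U(\epsilon_0)\ge c+1$. So $m_U(\epsilon)=c$ for some $\epsilon<\epsilon_0$. The last assertion of the theorem is Lemma \ref{sard}. \hfill$\Box$

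\subsection{The proof of Theorem \ref{neck}}

The cubic surface $N$ is simply connected and has $b_2=7$. As in Lemma \ref{rat}, $L_N$ is infinite-dimensional. The complement of a point in $N$ is homotopy equivalent to a wedge of $2$-spheres, and its inclusion is surjective on rational homotopy groups \cite{HL}. So $L_N$ is generated by $\pi_2(N)\otimes\Q$. This space is spanned by the classes of the lines on $N$.

The radical of $L_N$ is a finite-dimensional ideal, so it does not contain the classes of all the lines. Let $v:S^2\to N$ parametrize a line holomorphically, with class $a$ outside the radical. By Lemma \ref{rad}, $[x,a]$ has infinite order for some $x\in\pi_j(N)$ with $j$ arbitrarily large.

Let $\beta$ be the homotopy class of maps $M\to N$ with homology class $10a$, and put $m=10E(v)$. If $\omega$ is the K\"ahler form, then $E(u)\ge2\int u^*\omega$ for maps from any closed Riemann surface, with equality for $v$. Consequently
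\begin{equation}\label{cal}
\text{maps whose homology classes add up to $10a$ have total energy at least $m$.}
\end{equation}

\medskip
{\it Proof of 1).} Fix $\eta>0$ and put $y_0=v(\infty)$. Cutting off $v$ near $\infty$, we get a map $v':\R^2\to N$ in the class $a$, equal to $y_0$ outside a disc, with $E(v')\le E(v)+\eta$. Rescale it so that this disc has radius $\epsilon$. Represent $x$ by loops $x_z$, $z\in S^{j-1}$. For small $\epsilon$, (\ref{cost}) gives $E(x_z*v')\le E(v)+2\eta$.

Take a flat horizontal annulus in $M$ and two heights $t_1<t_2$ inside it. For $(z,\theta)\in S^{j-1}\times\R/\Z$, place $x_z*v'$ with its centre at $(\theta,t_1)$, and place $v'$ with its centre at $(-\theta,t_2)$. These maps have class $2a$ and energy at most $2E(v)+4\eta$.

As $\theta$ goes around the circle, each bubble passes once across the segment $s=0$, and the two pass in opposite directions. So the trace $S^{j-1}\times S^1\to\Omega N$ is homotopic to $xax^{-1}a^{-1}$. It is therefore $(j-1)$-essential over $\Q$.

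Now repeat the proof of Proposition \ref{side} with $r=5$ disjoint flat annuli, using these families as pieces. There the null-homotopy of the pieces served only to identify the homotopy class of $U_z$. We get, for each equicontinuous $\mathcal K$, a family in $\beta$ of energy at most $m+20\eta$ which is not homotopic into $\mathcal K$. Together with (\ref{cal}), this shows that $m=\inf_\beta E$. Since $\eta$ is arbitrary, the argument of Section 3.6 applies to every $c>m$.

\medskip
{\it Proof of 2).} By Lemma \ref{sard}, we can choose $c_i\notin\mathcal S$ decreasing to $m$. For fixed $i$, no subsequence of the sequence given by 1) at the level $c_i$ satisfies (\ref{EI}). By \cite[Proposition 1.4]{LW1}, that sequence has $\liminf\|\nabla u\|_{C^0}^{\alpha-1}>1$, and hence $\|\nabla u\|_{C^0}^{\sqrt{\alpha-1}}\to\infty$. So we may pick $\alpha_i$-harmonic maps $u_i\in\beta$ with
$$\alpha_i<1+\frac1i,\qquad E_{\alpha_i}(u_i)=|M|+c_i,\qquad\|\nabla u_i\|_{C^0}^{\sqrt{\alpha_i-1}}\ge i .$$

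Pass to a subsequence with limit $u_0$ and bubbles $v^j$. On each neck, the oscillation over each circle is small by $\epsilon$-regularity. So the neck, with its two ends capped by small discs, is homotopic to a map into a curve. Hence the homology classes of $u_0$ and of the $v^j$ add up to $10a$. By (\ref{weak}) and (\ref{cal}),
$$m=E(u_0)+\sum_j\mu_j^2E(v^j)\ge E(u_0)+\sum_jE(v^j)\ge m .$$
Therefore all $\mu_j=1$, and (\ref{EI}) holds. \hfill$\Box$

\section{Some comments and problems}

Theorem \ref{neck} shows that the energy identity for minimizers \cite{CT} does not extend to critical points whose energy is arbitrarily close to the minimum. Since cubic surfaces carry K\"ahler metrics of positive Ricci curvature, it also shows that the index bound in \cite{LLW} cannot be dropped. Theorem \ref{reg} explains why some selection of critical points, such as the entropy condition of \cite{L2}, is needed in every scheme of this kind.

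Corollary \ref{cor} gives a necessary condition only. We do not claim that an elliptic manifold carries a metric for which the energy identity holds. When $M$ is a sphere, we have treated only rational coefficients and the trivial homotopy class. We end with two questions.

\medskip
\noindent{\bf Problem 1.} Does case (b) of Theorem \ref{main} remain true for $M=S^2$?

\medskip
\noindent{\bf Problem 2.} Is there a metric on $\mathbb{CP}^2\#\mathbb{CP}^2$ or on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ for which the energy identity always holds? These are the two simply connected homotopy types in dimension four which Theorem \ref{main} and \cite{BR} leave undecided.

\begin{thebibliography}{FHJLT}

\bibitem[B-R]{BR} Bayer, C. and Roberts, A. M.: Energy identity and no neck property for $\varepsilon$-harmonic and $\alpha$-harmonic maps into homogeneous target manifolds. Calc. Var. Partial Differential Equations {\bf 65} (2026), Paper No. 57.

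\bibitem[C-T]{CT} Chen, J. and Tian, G.: Compactification of moduli space of harmonic mappings. Comment. Math. Helv. {\bf 74} (1999), 201--237.

\bibitem[D-K]{DK} Duzaar, F. and Kuwert, E.: Minimization of conformally invariant energies in homotopy classes. Calc. Var. Partial Differential Equations {\bf 6} (1998), 285--313.

\bibitem[FHJLT]{FHJLT} F\'elix, Y., Halperin, S., Jacobsson, C., L\"ofwall, C. and Thomas, J.-C.: The radical of the homotopy Lie algebra. Amer. J. Math. {\bf 110} (1988), 301--322.

\bibitem[FHLT]{FHLT} F\'elix, Y., Halperin, S., Lemaire, J.-M. and Thomas, J.-C.: Mod $p$ loop space homology. Invent. Math. {\bf 95} (1989), 247--262.

\bibitem[FHT1]{FHT1} F\'elix, Y., Halperin, S. and Thomas, J.-C.: Elliptic Hopf algebras. J. London Math. Soc. (2) {\bf 43} (1991), 545--555.

\bibitem[FHT2]{FHT2} F\'elix, Y., Halperin, S. and Thomas, J.-C.: Rational homotopy theory. Graduate Texts in Mathematics 205, Springer, 2001.

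\bibitem[FHT3]{FHT3} F\'elix, Y., Halperin, S. and Thomas, J.-C.: Growth and Lie brackets in the homotopy Lie algebra. Homology Homotopy Appl. {\bf 4} (2002), no. 2, 219--225.

\bibitem[G-Z1]{GZ1} Gao, R. and Zhu, M.: Min-max theory and existence of H-spheres with arbitrary codimensions. arXiv:2407.11945.

\bibitem[G-Z2]{GZ2} Gao, R. and Zhu, M.: Bubble tree convergence for $\alpha$-harmonic maps with free boundaries and applications to geometric flows. arXiv:2612.37409.

\bibitem[G]{G} Gerko, A.: On the structure of the set of semidualizing complexes. Illinois J. Math. {\bf 48} (2004), 965--976.

\bibitem[H-L]{HL} Halperin, S. and Lemaire, J.-M.: Suites inertes dans les alg\`ebres de Lie gradu\'ees. Math. Scand. {\bf 61} (1987), 39--67.

\bibitem[J-M]{JM} Jones, J. D. S. and McCleary, J.: String homology, and closed geodesics on manifolds which are elliptic spaces. arXiv:1409.8643.

\bibitem[J]{J} Jost, J.: Two-dimensional geometric variational problems. Wiley, Chichester, 1991.

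\bibitem[L1]{L1} Lamm, T.: Fourth order approximation of harmonic maps from surfaces. Calc. Var. Partial Differential Equations {\bf 27} (2006), 125--157.

\bibitem[L2]{L2} Lamm, T.: Energy identity for approximations of harmonic maps from surfaces. Trans. Amer. Math. Soc. {\bf 362} (2010), 4077--4097.

\bibitem[L-Z]{LZ} Li, J. and Zhu, X.: Energy identity and necklessness for a sequence of Sacks-Uhlenbeck maps to a sphere. Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire {\bf 36} (2019), 103--118.

\bibitem[L-L-W]{LLW} Li, Y., Liu, L. and Wang, Y.: Blowup behavior of harmonic maps with finite index. Calc. Var. Partial Differential Equations {\bf 56} (2017); arXiv:1512.05970.

\bibitem[L-W1]{LW1} Li, Y. and Wang, Y.: A weak energy identity and the length of necks for a Sacks-Uhlenbeck $\alpha$-harmonic map sequence. arXiv:0804.4404 (our numbering refers to this version); Adv. Math. {\bf 225} (2010), 1134--1184.

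\bibitem[L-W2]{LW2} Li, Y. and Wang, Y.: A counterexample to the energy identity for sequences of $\alpha$-harmonic maps. Pacific J. Math. {\bf 274} (2015), 107--123.

\bibitem[M-M]{MM} Milnor, J. W. and Moore, J. C.: On the structure of Hopf algebras. Ann. of Math. {\bf 81} (1965), 211--264.

\bibitem[P]{P} Palais, R. S.: Lusternik-Schnirelman theory on Banach manifolds. Topology {\bf 5} (1966), 115--132.

\bibitem[P-P]{PP} Paternain, G. P. and Petean, J.: Minimal entropy and collapsing with curvature bounded from below. Invent. Math. {\bf 151} (2003), 415--450.

\bibitem[S-U]{SU} Sacks, J. and Uhlenbeck, K.: The existence of minimal immersions of 2-spheres. Ann. of Math. {\bf 113} (1981), 1--24.

\bibitem[S]{S} Simon, L.: Theorems on regularity and singularity of energy minimizing maps. Birkh\"auser, Basel, 1996.

\end{thebibliography}
\end{document}
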